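# The Stokes conjecture without topological assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Varvaruca and Weiss proved the Stokes conjecture for weak solutions of the two-dimensional irrotational water-wave problem whose air region has locally finitely many components. They left open whether infinitely many air bubbles can accumulate at a degenerate stagnation point. We show that they cannot: every stagnation point is an isolated 120° corner bounded by two $C^1$ arcs. For variational solutions we identify the only obstruction to this conclusion. The main step is to show that the stream function has an almost constant height in the necks of a chain of small bubbles.

## 1. Introduction

Write $z=x+iy$. As in [VW], the $y$-axis points into the fluid. Let $\Omega\subset\mathbb C$ be a bounded domain meeting $\{y=0\}$. We study

$$\Delta u=0\ \text{ in }\Omega\cap\{u>0\},\qquad |\nabla u|^2=y\ \text{ on }\Omega\cap\partial\{u>0\}.$$

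We always assume that $u\in C(\Omega)\cap W^{1,2}_{\rm loc}(\Omega)$ is nonnegative, vanishes on $\{y\le0\}$, and is harmonic in $\{u>0\}$. Put $\chi=1_{\{u>0\}}$. The following two notions are those of [VW].

* $u$ is a **weak solution** if, locally in $\{y>0\}$, the free boundary $\partial\{u>0\}$ consists of an $\mathcal H^1$-null set and a relatively open $C^{2,\alpha}$ curve, up to which $u$ is $C^1$ and on which $|\nabla u|^2=y$.
* $u$ is a **variational solution** if for all $\xi\in C_c^1(\Omega;\mathbb R^2)$
$$\int |\nabla u|^2\operatorname{div}\xi-2\nabla u\cdot D\xi\,\nabla u+\chi\operatorname{div}(y\xi)=0. \tag{1.1}$$

By [VW, Lemma 3.4], a weak solution is variational if
$$|\nabla u|^2\le Cy^+\quad\text{locally in }\Omega. \tag{1.2}$$

The set of *stagnation points* is $\mathcal S=\Omega\cap\partial\{u>0\}\cap\{y=0\}$. The Stokes corner flow is
$$U(re^{i\theta})=\tfrac{\sqrt2}{3}r^{3/2}\cos\big(\tfrac32(\theta-\tfrac\pi2)\big)\quad\text{for }\tfrac\pi6<\theta<\tfrac{5\pi}6,\qquad U=0\text{ elsewhere}.$$
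We call $x_0\in\mathcal S$ a **Stokes corner** if both of the following hold.

* As $r\to0$, $r^{-3/2}u(x_0+r\,\cdot)\to U$ locally uniformly and in $W^{1,2}_{\rm loc}$.
* Near $x_0$ we have $\{u>0\}=\{y>\gamma(x)\}$, where $\gamma(x_0)=0$, $\gamma$ is $C^1$ up to $x_0$ on each side, and $\gamma'(x_0\pm)=\pm1/\sqrt3$.

### Previous results

Amick, Fraenkel and Toland [AFT] and Plotnikov [P] proved the Stokes conjecture at isolated stagnation points of symmetric monotone waves.

Varvaruca and Weiss [VW, Theorem A] proved it for weak solutions with $|\nabla u|^2\le y^+$, provided that $\{u=0\}$ has locally finitely many components. Without this proviso, their Theorem B allows a locally finite set $\Sigma$ of degenerate stagnation points, at which other stagnation points might accumulate. They remark that there seems to be no obvious reason precluding such points when there are infinitely many air components.

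McCurdy [M] excluded cusps under the weaker bound (1.2). Du, Pu and Yang [DPY] did so for variational solutions, in all dimensions and with vorticity.

The strongest result we know is due to Du, Yang and Zhang [DYZ]. They prove that every variational solution satisfies (1.2), and that every stagnation point either has the blow-up $U$ or is degenerate with full density. To exclude the second case they still assume that $u$ is a weak solution with locally finitely many air components. For the $C^1$ arcs they also assume that the free boundary has no singular points in $\{y>0\}$.

### New results

**Theorem 1.** *Let $u$ be a weak solution satisfying (1.2). Then every stagnation point is a Stokes corner, and $\mathcal S$ is locally finite.*

Thus the hypothesis on the air components can be dropped from [VW] and [DYZ], and the set $\Sigma$ of [VW, Theorem B] is always empty. For weak solutions, (1.2) is equivalent to (1.1). It cannot be omitted, as $u=y^+$ shows.

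Theorem 1 follows from a statement with no regularity or growth hypothesis. A **fold** of $u$ is a disc in $\Omega\cap\{y>0\}$ on which $u=|h|$, where $h$ is harmonic, vanishes at the centre, and satisfies $0<|\nabla h|^2<y$. A fold contains an analytic free boundary arc that has fluid on both sides and along which Bernoulli's condition fails.

**Theorem 2.** *Let $u$ be a variational solution and $x_0\in\mathcal S$. Then either $x_0$ is a Stokes corner, or every neighbourhood of $x_0$ contains a fold.*

A weak solution has no folds, because Bernoulli's condition holds $\mathcal H^1$-a.e. on its free boundary. Stokes corners are isolated in the relatively closed set $\mathcal S$. So Theorem 2 implies Theorem 1.

The second alternative does occur. Given an integer $N\ge2$, the Cauchy–Kovalevskaya theorem gives a harmonic $h$ near $0$ with $h=0$ and $\partial_\nu h=x^{N-1}$ on the curve $y=x^{2N-2}$. Let $u=|h|$ above the curve and $u=0$ below it. Since (1.1) is quadratic in $\nabla u$ and $|\nabla h|^2=y$ on the curve, $u$ is a variational solution. The origin is a stagnation point but not a Stokes corner.

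### Method

Near a degenerate point, the frequency formula of [VW] and a conformal map reduce the problem to solutions close to $|x|$ with a very large Bernoulli constant. One should picture a chain of tiny bubbles along the $y$-axis, like the row of hollow vortices in [BSS]. We measure the height of the necks between the bubbles by $s(y)=\min_xu(x,y)$.

We show that the weighted area of the air is much smaller than $\sup s$. We also show that this area controls the variation of the neck height along the chain, through a cancellation in the Beurling kernel. Hence the neck height cannot decay towards the stagnation point, unless it vanishes identically, which gives a fold. The proof assumes nothing about the shape or number of the bubbles.

The representation of the Hopf differential by Cauchy and Beurling transforms is also used in [DHN] and [DYZ]. The Appendix contains a short proof of (1.2) for variational solutions, so that our theorems do not depend on preprints.

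## 2. Bernoulli pairs

Let $\partial=\frac12(\partial_x-i\partial_y)$ and $\bar\partial=\frac12(\partial_x+i\partial_y)$. For a nonnegative subharmonic function $u$, which is automatically locally bounded and in $W^{1,2}_{\rm loc}$, write
$$f=2\partial u=u_x-iu_y,\qquad \omega=\Delta u=2\bar\partial f\ge0 .$$
Since $u$ is locally bounded, $\omega$ has locally finite logarithmic energy. In particular it has no atoms.

We use the following standard facts. A sequence $u_k\ge0$ of subharmonic functions bounded in $L^1_{\rm loc}$ has a subsequence converging in $L^1_{\rm loc}$ to a subharmonic $u_0\ge 0$. The convergence then holds in $W^{1,1}_{\rm loc}$, we have $\omega_k\rightharpoonup\omega_0$, and
$$\limsup u_k(z_k)\le u_0(z)\quad\text{whenever }z_k\to z. \tag{2.1}$$

The next lemma is Delort's concentration-cancellation argument [De]; see also [EM].

**Lemma 2.1.** *Let $u\ge0$ be subharmonic in an open set $G$, and let $B\Subset G$ be a disc. Let $\nu$ be a measure with compact support in $G$ such that $0\le\nu\le\omega$ and $\nu=\omega$ on $B$. Then $g=f-\frac1{2\pi}\int\frac{d\nu(\zeta)}{z-\zeta}$ is holomorphic in $B$, and for $\eta\in C_c^\infty(B)$*
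$$-\int f^2\,\bar\partial\eta=\int g\eta\,d\nu+\frac1{4\pi}\iint\frac{\eta(\zeta)-\eta(\zeta')}{\zeta-\zeta'}\,d\nu(\zeta)\,d\nu(\zeta'). \tag{2.2}$$
*If nonnegative subharmonic functions $u_k$ converge to $u_0$ in $L^1_{\rm loc}$, then $f_k^2\to f_0^2$ as distributions.*

*Proof.* We have $\bar\partial g=0$ in $B$. To get (2.2), expand $f^2$ and use
$$\int\frac{\bar\partial\eta(z)}{z-\zeta}\,dx\,dy=-\pi\eta(\zeta),\qquad \frac1{(z-\zeta)(z-\zeta')}=\frac1{\zeta-\zeta'}\Big(\frac1{z-\zeta}-\frac1{z-\zeta'}\Big).$$
The finite logarithmic energy of $\nu$ justifies Fubini's theorem.

For the last claim take $\nu_k=\psi\omega_k$, with a fixed cutoff $\psi$ equal to $1$ on $B$. Then $g_k\to g_0$ as distributions, hence locally uniformly in $B$. The kernel in the double integral is bounded and is continuous off the diagonal, which is $\nu_0\otimes\nu_0$-null. So (2.2) passes to the limit. ∎

Regard $\xi$ as complex valued. The integrand in (1.1) equals $2\operatorname{Re}\big(\chi\,\partial(y\xi)-f^2\bar\partial\xi\big)$. Hence (1.1) says that $\bar\partial(f^2)=y\,\partial\chi$.

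**Definition.** A *Bernoulli pair* $(u,q)$ in an open set $G$ consists of a smooth function $q>0$ and a locally Lipschitz function $u\ge0$, harmonic in $\{u>0\}$, such that
$$\bar\partial(f^2)=q\,\partial\chi . \tag{2.3}$$

Such a $u$ is subharmonic. By (1.2), a variational solution gives a Bernoulli pair $(u,y)$ in $\Omega\cap\{y>0\}$. If $(u,q)$ is a Bernoulli pair, $\varphi$ is conformal and $A>0$, the chain rule shows that
$$\big(A^{-1}u\circ\varphi,\ A^{-2}|\varphi'|^2\,q\circ\varphi\big)$$
is a Bernoulli pair.

Put $m=q(1-\chi)$ and $b=\partial\log q$. We call $\mu=m\,dx\,dy$ the *air measure*. Equation (2.3) reads
$$\bar\partial(f^2)=-\partial m+bm. \tag{2.4}$$
Let $T$ denote convolution with $1/(\pi z)$. In every disc $B\Subset G$, (2.4) gives
$$f^2=\Phi-\partial T(m1_B)+T(bm1_B),\qquad\Phi\text{ holomorphic in }B. \tag{2.5}$$
At points $z\in B$ with $u(z)>0$ this means
$$f(z)^2-\Phi(z)=\frac1\pi\int_B\Big(\frac1{(z-\zeta)^2}+\frac{b(\zeta)}{z-\zeta}\Big)d\mu(\zeta). \tag{2.6}$$

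For constant $q$, the next lemma is contained in the work of Kriventsov and Weiss [KW].

**Lemma 2.2.** *For a Bernoulli pair, $\chi\in BV_{\rm loc}$ and $\sqrt q\,|D\chi|\le\omega$.*

*Proof.* Let $\beta_t(s)=\min\{1,(s-t)^+/t\}$. Fix a cutoff $\psi\ge0$, and let $\xi$ be a test function with $|\xi|\le\psi$. In $\{u>0\}$ the function $f^2$ is holomorphic and $u$ is harmonic. Using the Lipschitz bound,
$$\Big|\int\beta_t(u)f^2\bar\partial\xi\Big|\le\int\psi\,\beta_t'(u)|\nabla u|^3\le C\int\psi\,\beta_t'(u)|\nabla u|^2=-C\int\beta_t(u)\nabla u\cdot\nabla\psi\le C_\psi .$$
Let $t\to0$, noting that $f=0$ a.e. on $\{u=0\}$. It follows that $q\,\partial\chi$ is a Radon measure, so $\chi\in BV_{\rm loc}$.

Let $z_0$ be a point of the reduced boundary. After a rotation, $\chi(z_0+r\,\cdot)\to1_{\{x>0\}}$. Any limit $u_0$ of $u(z_0+r\,\cdot)/r$ is Lipschitz and subharmonic, and vanishes on $\{x<0\}$. By Lemma 2.1, and since $\partial1_{\{x>0\}}=\bar\partial1_{\{x>0\}}$, the function $f_0^2-q(z_0)1_{\{x>0\}}$ is entire. It vanishes on a half-plane, hence everywhere. Therefore $u_0=\sqrt{q(z_0)}\,x^+$.

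Thus $\omega(B_r(z_0))/2r\to\sqrt{q(z_0)}$, while $|D\chi|(B_r(z_0))/2r\to1$. Differentiation of measures gives the claim. ∎

Suppose that $|\nabla\log q|\le1$, and that $D$ is a disc or square of diameter at most $2$. Lemma 2.2 and the relative isoperimetric inequality give
$$\mu(D)\le C\,\omega(D)^2\qquad\text{if }|D\cap\{u=0\}|\le\tfrac12|D|. \tag{2.7}$$

**Lemma 2.3.** *Let $(u_k,q_k)$ be Bernoulli pairs in a disc $G$, with $|\nabla\log q_k|\le1$ and $\inf q_k\to\infty$. Suppose $u_k\to u_0\not\equiv0$ in $L^1_{\rm loc}$. Then $\mu_k(Y)\to0$ for every compact $Y\subset G$.*

*Proof.* By Lemma 2.2, $|D\chi_k|\to0$ locally. Since $u_0\not\equiv0$, it follows that $\chi_k\to1$ in $L^1_{\rm loc}$.

Fix a compact neighbourhood $Y'\subset G$ of $Y$, and let $\varepsilon>0$. As $\omega_0$ has no atoms, we can cover $Y$, up to a Lebesgue null set, by finitely many disjoint open squares $D_i\subset Y'$ with $\omega_0(\overline{D_i})<\varepsilon$. For large $k$, (2.7) gives
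$$\mu_k(Y)\le C\sum_i\omega_k(D_i)^2\le C\varepsilon\,\omega_k(Y').$$
The masses $\omega_k(Y')$ are bounded and $\varepsilon$ is arbitrary. ∎

The next lemma says that small bubbles cannot be in equilibrium in an almost uniform stream. The proof is a De Giorgi type iteration.

**Lemma 2.4.** *There is $\delta_0>0$ with the following property. Let $(u,q)$ be a Bernoulli pair in $B_2$ with $|\nabla\log q|\le1$. If $\|u-x-c\|_{L^1(B_2)}\le\delta_0$ for some $c\ge2$, then $u$ is harmonic in $B_{1/2}$.*

*Proof.* Let $r_j=\frac12+2^{-j-1}$ and $a_j=\omega(B_{r_j})$. Then $a_0\le C\delta_0$. Also $|B_1\cap\{u=0\}|\le\delta_0$, so $\mu(B_{r_j})\le Ca_j^2$ by (2.7).

Apply Lemma 2.1 with $B=B_1$ and $\nu=\omega|_{B_1}$. The mean value property with a smooth radial kernel gives $|g-1|\le C\delta_0\le\frac12$ in $B_{7/8}$.

Choose $0\le\eta\le1$ equal to $1$ on $B_{r_{j+1}}$, supported in $B_{(r_j+r_{j+1})/2}$, with $|\nabla\eta|\le C2^j$. By (2.4), the left side of (2.2) equals $\int(\partial\eta+b\eta)\,d\mu=O(2^ja_j^2)$. The part of the double integral over $B_{r_j}\times B_{r_j}$ is also $O(2^ja_j^2)$. For $i<j$, the annulus $B_{r_i}\setminus B_{r_{i+1}}$ is at distance at least $2^{-i-4}$ from $\operatorname{supp}\eta$. Taking real parts in (2.2), we obtain
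$$\Big(\frac12-C\sum_{i<j}2^ia_i\Big)\int\eta\,d\omega\le C2^ja_j^2 .$$
Suppose $a_i\le4^{-i}a_0$ for $i\le j$. If $\delta_0$ is small, the bracket is at least $\frac14$, and $a_{j+1}\le4C\,8^{-j}a_0^2\le4^{-j-1}a_0$. By induction $\omega(B_{1/2})=0$. ∎

Applying the lemma on small discs gives the following.

**Corollary 2.5.** *Let $(u_k,q_k)$ be Bernoulli pairs in $G$ with $|\nabla\log q_k|$ locally uniformly bounded. Suppose $u_k\to|x-a|+c$ in $L^1_{\rm loc}(G)$, where $c\ge0$. Then on each compact subset of $G\setminus\{x=a\}$, the $u_k$ are eventually harmonic and converge in $C^1$.*

By Corollary 2.5, (2.1) and an argument by contradiction, we can fix $\delta_1\in(0,1)$ with the following property. Every Bernoulli pair in $B_2$ with $|\nabla\log q|\le1$ and $\|u-|x|\|_{L^1(B_2)}\le\delta_1$ satisfies
$$u(x,y)>u(0,y)\quad\text{and}\quad|f-\operatorname{sgn}x|\le\tfrac14\qquad\text{on }\overline{B_1}\cap\{|x|\ge\tfrac18\}. \tag{2.8}$$

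## 3. The neck height along a chain

Throughout this section we assume:

**(H)** $(u_k,q_k)$ are Bernoulli pairs in $B_{10}$, $\ |\nabla\log q_k|\le1$, $\ \inf q_k\to\infty$, and $u_k\to|x|$ in $L^1(B_{10})$.

Define the *neck height* and the *valley* by
$$s_k(y)=\min_{|x|\le1}u_k(x,y)\quad(|y|\le5),\qquad Z_k=\{(x,y):|x|\le1,\ |y|\le5,\ u_k(x,y)=s_k(y)\}.$$
The set $Z_k$ is compact and meets every horizontal line with $|y|\le5$. For $w\in Z_k$ and $0<r\le1$ put
$$e_k(w,r)=\big\|r^{-1}u_k(w+r\,\cdot)-|x|\big\|_{L^1(B_2)}.$$

By (2.1), Corollary 2.5 and Lemma 2.3,
$$\max s_k\to0,\qquad\max_{Z_k}|x|\to0,\qquad\mu_k(B_8)\to0,\qquad\max_{Z_k\times[\rho,1]}e_k\to0\ \text{ for each fixed }\rho>0. \tag{3.1}$$
We take $k$ so large that $Z_k\subset\{|x|\le\frac1{16}\}$ and that every zero of $u_k$ in $B_8\cap\{|y|\le5\}$ lies in $Z_k$.

For any fixed disc $B\subset B_8$, the holomorphic functions in (2.5) satisfy
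$$\Phi_k\to1\quad\text{locally uniformly in }B. \tag{3.2}$$
Indeed, $f_k^2\to1$ as distributions and $m_k\to0$ in $L^1(B)$.

Lemma 2.3, applied to subsequences of the rescalings $r^{-1}u_k(w+r\,\cdot)$, shows that
$$\varepsilon_k:=\sup\{r^{-2}\mu_k(B_r(w)):\ w\in Z_k,\ 0<r\le1,\ e_k(w,r)\le\delta_1\}\longrightarrow0 .$$

For $0<\rho\le1$, call $w\in Z_k$ **$\rho$-flat** if $e_k(w,r)\le\delta_1$ for all $r\in[\rho,1]$. By (2.8), a $\rho$-flat point $w$ satisfies the cone condition
$$|\operatorname{Re}(z-w)|\le\tfrac18\max\{\rho,|z-w|\}\qquad\text{for all }z\in Z_k. \tag{3.3}$$
(For $|z-w|>1$ this follows from $Z_k\subset\{|x|\le\frac1{16}\}$.)

If a Borel set $Y\subset Z_k$ consists of $\rho$-flat points, then
$$\mu_k(Y)\le\varepsilon_k\,\rho\,(\rho+2\operatorname{diam}Y). \tag{3.4}$$
To see this, take a maximal $\rho$-separated subset of $Y$. By (3.3) the imaginary parts of its points differ by at least $\rho/2$, so it has at most $1+2\operatorname{diam}Y/\rho$ points. The discs of radius $\rho$ about these points cover $Y$.

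### 3.1 Blow-ups in the valley

**Lemma 3.1.** *Let $w_k\in Z_k$ with $|\operatorname{Im}w_k|\le4$, let $0<\rho_k\to0$, and let $K\ge1$. Suppose that $e_k(z,r)\le\delta_1$ whenever*
$$z\in Z_k\cap B_1(w_k)\quad\text{and}\quad K(\rho_k+|z-w_k|^{3/2})\le r\le1 .$$
*Then, along a subsequence, there is $c\ge0$ such that $v_k:=\rho_k^{-1}u_k(w_k+\rho_k\,\cdot)\to|x|+c$ in $L^1_{\rm loc}(\mathbb C)$. Moreover*
$$\limsup\frac{s_k(\operatorname{Im}w_k)}{\rho_k}\le c,\qquad\frac{s_k(\operatorname{Im}w_k+\rho_ky)}{\rho_k}\to c\quad\text{for a.e. }y\in\mathbb R .$$

*Proof.* The point $w_k$ is $K\rho_k$-flat, so $v_k$ is bounded in $L^1_{\rm loc}$. Pass to a subsequence with a subharmonic limit $v_0\ge0$.

Apply (3.4) to $Z_k\cap B_t(w_k)$ with $\rho=K(\rho_k+t^{3/2})$. For some $t_0=t_0(K)>0$ this gives
$$\mu_k(B_t(w_k))\le C_K\varepsilon_k(\rho_kt+t^{5/2})\qquad(\rho_k\le t\le t_0).$$
Summing over dyadic annuli,
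$$\int_{B_8}\frac{d\mu_k(\zeta)}{\rho_k^2+|\zeta-w_k|^2}\le C_K\big(\varepsilon_k+\mu_k(B_8)\big)\to0. \tag{3.5}$$

Let $\eta\in C_c^\infty(\mathbb C)$ and $\eta_k=\rho_k^{-2}\eta((\cdot-w_k)/\rho_k)$. On $B_8$ we have
$$|\partial T\eta_k(\zeta)|+|T\eta_k(\zeta)|\le C_\eta(\rho_k^2+|\zeta-w_k|^2)^{-1}.$$
Test (2.5), for $B=B_8$, with $\eta_k$. By (3.2) and (3.5), $\int(2\partial v_k)^2\eta\to\int\eta$. Lemma 2.1 now gives $(2\partial v_0)^2=1$, that is, $\partial_yv_0=0$ and $|\partial_xv_0|=1$ a.e. So $v_0$ is a nonnegative convex function of $x\in\mathbb R$ with slope $\pm1$. Hence $v_0=|x-a|+c$ with $c\ge0$.

Since $w_k\in Z_k$, we have $v_k(0)\le v_k(a)$. By (2.1), $\limsup v_k(0)\le c$, which is the first claim about $s_k$. If $a\neq0$, Corollary 2.5 would give $v_k(0)\to|a|+c>c$. So $a=0$.

By $W^{1,1}_{\rm loc}$ convergence and Fubini's theorem, along a further subsequence $v_k(\cdot,y)\to|\cdot|+c$ locally uniformly for a.e. $y$. By (3.3), the rescaled valley points on such a line satisfy $|x|\le K+|y|$. So the minimum values converge to $c$. ∎

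### 3.2 Flatness persists down to the neck height

**Proposition 3.2.** *Let $z_k\in Z_k$ with $|\operatorname{Im}z_k|\le3$, and let $0<r_k\le1$. Suppose that*
$$s_k(y)\le S_k+\Lambda(y-\operatorname{Im}z_k)^2\qquad(|y|\le5),$$
*where $\Lambda\ge0$ is fixed, $S_k\ge0$ and $S_k/r_k\to0$. Then $\sup_{r_k\le r\le1}e_k(z_k,r)\to0$.*

*Proof.* Suppose not. After passing to a subsequence and increasing $r_k$, we have $e_k(z_k,r_k)\ge\delta$ for some $\delta\in(0,\delta_1]$. Let $(w_k,\rho_k)$ maximize $r-|z-z_k|^{3/2}$ over the compact set
$$\mathcal B_k=\{(z,r)\in Z_k\times[r_k,1]:\ e_k(z,r)\ge\delta\}.$$
Comparison with $(z_k,r_k)$ gives $|w_k-z_k|^{3/2}\le\rho_k$, and (3.1) gives $\rho_k\to0$. Every $(z,r)\in\mathcal B_k$ satisfies
$$r\le\rho_k+|z-z_k|^{3/2}\le\rho_k+\sqrt2\,\big(|z-w_k|^{3/2}+\rho_k\big)<3\big(\rho_k+|z-w_k|^{3/2}\big).$$
So Lemma 3.1 applies with $K=3$. For each $y$,
$$s_k(\operatorname{Im}w_k+\rho_ky)\le S_k+\Lambda(\rho_k^{2/3}+\rho_k|y|)^2=o(\rho_k).$$
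Hence $c=0$. This means $e_k(w_k,\rho_k)\to0$ along a subsequence, a contradiction. ∎

**Corollary 3.3.** *Suppose $s_k\equiv0$ for all $k$. Then for large $k$ we have $u_k=|h_k|$ in the square $(-1,1)^2$, where $h_k$ is harmonic, has a zero in the square, and satisfies $0<|\nabla h_k|^2<q_k$.*

*Proof.* Proposition 3.2 applies with $S_k=0$ and arbitrary $z_k,r_k$. So for large $k$, every $z\in Z_k$ with $|\operatorname{Im}z|\le3$ is $\rho$-flat for every $\rho>0$. By (3.3) these points form a Lipschitz graph over the $y$-axis. In $B_3$ this graph is the zero set of $u_k$.

Thus $\mu_k(B_3)=0$, and (2.5) gives $f_k^2=\Phi_k$ in $B_3$. In the square, $\sqrt{\Phi_k}\to1$ uniformly. By continuity and Corollary 2.5, $f_k=\sqrt{\Phi_k}$ to the right of the graph and $f_k=-\sqrt{\Phi_k}$ to the left. Take $h_k$ with $2\partial h_k=\sqrt{\Phi_k}$, vanishing at a point of the graph. ∎

### 3.3 The neck height cannot drop

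This is the main step.

**Proposition 3.4.** *There are no constants $\Lambda\ge1$, $\vartheta<1$ and numbers $d_k\in(0,\frac15]$ such that, for all $k$, we have $S_k:=s_k(0)>0$ and*

1. *$s_k(y)\le\Lambda(d_k^2+y^2)$ for $|y|\le5$;*
2. *$s_k(y)\le\Lambda S_k$ for $|y|\le5d_k$;*
3. *$s_k(y)\le\vartheta S_k$ for $-2d_k\le y\le-d_k$.*

*Proof.* Suppose that they exist. We pass to subsequences freely.

**Step 1: rescaling.** Choose $w_k\in Z_k$ with $\operatorname{Im}w_k=0$. Then $\sup_{d_k\le r\le1}e_k(w_k,r)\to0$. If $d_k\to0$, this follows from condition 1 and Proposition 3.2. If $d_k$ is bounded below, it follows from (3.1).

Taking $r=5d_k$, we see that $d_k^{-1}u_k(w_k+d_k\,\cdot)$ again satisfies (H). By (3.3), the points of $Z_k$ with $|y|\le5d_k$ satisfy $|x-\operatorname{Re}w_k|<d_k$. So the neck height of the rescaled function is $s_k(d_ky)/d_k$.

We replace $u_k$ by this rescaling and redefine $s_k$, $S_k$, $Z_k$ and $\varepsilon_k$ accordingly. Now
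$$0<S_k=s_k(0)\to0,\qquad s_k\le\Lambda S_k\ \text{ on }[-5,5],\qquad s_k\le\vartheta S_k\ \text{ on }[-2,-1].$$

**Step 2: two blow-ups.** There is $K\ge1$ such that, for large $k$, every $z\in Z_k$ with $|\operatorname{Im}z|\le3$ is $KS_k$-flat. Otherwise a diagonal subsequence would contradict Proposition 3.2.

Choose $w_k^0,w_k^1\in Z_k$ with imaginary parts $0$ and $-1$. Lemma 3.1 with $\rho_k=S_k$ gives
$$S_k^{-1}u_k(w_k^j+S_k\,\cdot)\to|x|+c_j\quad(j=0,1),\qquad c_0\ge1,\quad c_1\le\vartheta. \tag{3.6}$$
We will obtain a contradiction by showing that $c_0=c_1$.

Drop the index $k$, and put $\rho=KS$ and $\ell=\frac14$. By (3.4), for $w\in\{w^0,w^1\}$,
$$\mu(B_2\cap B_t(w))\le C\varepsilon\rho\,t\quad(t\ge\rho),\qquad\mu(B_2)\le C\varepsilon\rho. \tag{3.7}$$
Use (2.5) with $B=B_2$, and let $g=\sqrt\Phi$. By (3.2), $g\to1$ in $C^1(\overline{B_{3/2}})$. Let $h$ be a real harmonic function in $B_{3/2}$ with $2\partial h=g$. For $\rho\le t\le\ell$ define
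$$J(w,t)=(u-h)(w+t)+(u+h)(w-t).$$
By (3.6), Corollary 2.5 and $h_x\to1$,
$$J(w^j,\rho)/S\to2(K+c_j)-2K=2c_j. \tag{3.8}$$

**Step 3: moving away from the chain.** We claim that for $w\in\{w^0,w^1\}$,
$$|J(w,\ell)-J(w,\rho)|\le C\varepsilon\rho. \tag{3.9}$$
Let $I=\{t\in\mathbb R:\rho\le|t|\le\ell\}$. For $t\in I$ set
$$F(t)=(\operatorname{sgn}t)f(w+t),\qquad E(t)=F(t)^2-g(w+t)^2 .$$
Since $w$ is $\rho$-flat, (2.8) gives $u(w+t)>0$ and $|F(t)-1|\le\frac14$. Differentiating $J$ in $t$ yields
$$J(w,\ell)-J(w,\rho)=\operatorname{Re}\int_I\big(F(t)-g(w+t)\big)\,dt .$$
Since $|F+g|\ge1$, we have $|F-g|\le|E|$. The identity $E=2g(F-g)+(F-g)^2$ then gives
$$F(t)-g(w+t)=\frac{E(t)}{2g(w)}+O\big(|t||E(t)|+|E(t)|^2\big). \tag{3.10}$$

Let $\nu$ be the translate of $\mu|_{B_2}$ by $-w$. By (2.6),
$$E(t)=\frac1\pi\int\Big(\frac1{(t-\zeta)^2}+\frac{b(w+\zeta)}{t-\zeta}\Big)d\nu(\zeta).$$
The measure $\nu$ is carried by $Z-w$. So (3.3) gives
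$$|t-\zeta|^2\ge\tfrac12(t^2+|\zeta|^2)\qquad\text{for }t\in I,\ \zeta\in\operatorname{supp}\nu. \tag{3.11}$$
By (3.7) and dyadic summation, for $t\in I$,
$$\int\frac{d\nu}{t^2+|\zeta|^2}\le\frac{C\varepsilon\rho}{|t|},\qquad\int\frac{d\nu}{|t|+|\zeta|}\le C\varepsilon\rho\log\frac1{|t|}. \tag{3.12}$$
Hence $|E(t)|\le C\varepsilon\rho/|t|$, and the error term in (3.10) has integral $O(\varepsilon\rho)$ over $I$. The part of $E$ containing $b$ also has integral $O(\varepsilon\rho)$.

In the remaining term, taking absolute values would lose a factor $\log(1/\rho)$. However, the contributions from the two sides of the chain cancel:
$$\int_I\frac{dt}{(t-\zeta)^2}=\frac{2\rho}{\rho^2-\zeta^2}-\frac{2\ell}{\ell^2-\zeta^2}.$$
By (3.11) with $t=\pm\rho$ and $t=\pm\ell$, the modulus of the right side is at most
$$\frac{4\rho}{\rho^2+|\zeta|^2}+\frac{4\ell}{\ell^2+|\zeta|^2}.$$
By (3.12), the $\nu$-integral of this expression is $O(\varepsilon\rho)$. This proves (3.9).

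**Step 4: moving parallel to the chain.** For large $k$, the two segments joining $w^0\pm\ell$ to $w^1\pm\ell$ lie in $B_{3/2}$, at distance at least $\frac18$ from $Z$. On them $\pm f\to1$ uniformly, by Corollary 2.5. So (2.6) and (3.7) give, on the respective segments,
$$|\nabla(u\mp h)|=|\pm f-g|\le|f^2-\Phi|\le C\mu(B_2)\le C\varepsilon\rho .$$
Therefore $|J(w^0,\ell)-J(w^1,\ell)|\le C\varepsilon\rho$. Together with (3.9), this yields
$$|J(w^0,\rho)-J(w^1,\rho)|\le CK\varepsilon_kS_k=o(S_k).$$
By (3.8), $c_0=c_1$. This contradicts (3.6). ∎

## 4. Degenerate stagnation points

From now on $u$ is a variational solution and $0\in\mathcal S$. Write $u_r=r^{-3/2}u(r\,\cdot)$ and $\chi_r=\chi(r\,\cdot)$.

By (1.2) and Lemma 2.2, we have
$$\int_{B_r(x_0)\cap\{y>0\}}\sqrt y\,|D\chi|\le\omega(B_r(x_0))\le Cr^{3/2}$$
locally for real $x_0$. Likewise $|D\chi|(B_r(z))\le Cr$ locally in $\{y>0\}$. So the hypotheses of the following results are satisfied.

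**(V1)** [VW, Lemmas 4.1 and 4.2, Propositions 4.7 and 5.4]. As $r\to0$, $u_r$ converges locally uniformly and in $W^{1,2}_{\rm loc}$, and $\chi_r$ converges in $L^1_{\rm loc}$. The limit of $(u_r,\chi_r)$ is one of
$$\text{(a) }\ (U,1_{\{U>0\}}),\qquad\text{(b) }\ (0,0),\qquad\text{(c) }\ (0,1_{\{y>0\}}).$$

**(V2)** [VW, Theorem 10.1]. In case (c), let $M(r)=\big(r^{-1}\int_{\partial B_r}u^2\big)^{1/2}$. Then there is an integer $N\ge2$ such that
$$u(rz)/M(r)\to\sqrt{2/\pi}\;|\operatorname{Im}z^N|\,1_{\{y>0\}}\quad\text{weakly in }W^{1,2}(B_1)\text{ as }r\to0 .$$

In (V2), comparing the scales $r$ and $\lambda r$ shows that $M(\lambda r)/M(r)\to\lambda^N$ for each $\lambda>0$. So the convergence also holds in $L^2_{\rm loc}(\mathbb C)$. Since $u_r\to0$, we have $M(r)=o(r^{3/2})$.

**Proposition 4.1.** *In case (c), every neighbourhood of $0$ contains a fold.*

*Proof.* **Step 1: straightening.** On the upper half-plane let $\varphi(z)=(iz)^{1/N}$, with $\arg(iz)\in(\frac\pi2,\frac{3\pi}2)$. Its image is the sector $\frac\pi{2N}<\theta<\frac{3\pi}{2N}$, which lies in $\{y>0\}$ because $N\ge2$. Put
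$$v=u\circ\varphi,\qquad q=|\varphi'|^2\operatorname{Im}\varphi,\qquad A(r)=\sqrt{2/\pi}\,M(r^{1/N}),\qquad\alpha=\tfrac3{4N}.$$
Then $(v,q)$ is a Bernoulli pair in an upper half-disc about $0$. The function $q$ is homogeneous of degree $3/N-2$, and $v\le C|z|^{2\alpha}$. As $r\to0$,
$$\frac{v(rz)}{A(r)}\to|x|\ \text{ in }L^1_{\rm loc}(\{y>0\}),\qquad\frac{r^2q(rz)}{A(r)^2}\to\infty\ \text{ locally uniformly in }\{y>0\}. \tag{4.1}$$
For small $y>0$ let $s(y)=\min_{|x|\le y}v(x,y)$. This function is continuous, and $s(y)\le Cy^{2\alpha}$.

Fix $L\ge20$ so large that $z\mapsto\log q(i+z/L)$ is $1$-Lipschitz on $B_{10}$. For any sequence $y_k\to0^+$, the functions
$$u_k(z)=\frac L{A(y_k)}\,v\big(y_k(i+z/L)\big) \tag{4.2}$$
satisfy (H), by (4.1). By Corollary 2.5 and (2.1), the minimum defining $s(y)$ is attained only at points with $|x|=o(y)$. So for large $k$ the neck height of $u_k$ is
$$s_k(y)=\frac L{A(y_k)}\,s\big(y_k(1+y/L)\big),\qquad|y|\le5. \tag{4.3}$$

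If $s$ vanishes on some interval $(0,y_*)$, then Corollary 3.3 applies. Its conclusion is invariant under conformal maps and rescaling, so $u$ has folds arbitrarily close to $0$. It remains to rule out that $s$ is positive at points arbitrarily close to $0$. Suppose that it is.

**Step 2: choosing a point and a scale.** Take $r_k\to0^+$. For $\tau\le1$ and $t>0$ put
$$\sigma_k(\tau)=\frac{s(r_ke^\tau)}{A(r_k)},\qquad W_t(\tau)=e^{\alpha\tau}\big(\tau+\sqrt{\tau^2+t}\big)^2 .$$
Fix $k$. We have $\sigma_k(\tau)=O(e^{2\alpha\tau})$, so $\sigma_k/W_t\to0$ as $\tau\to-\infty$, uniformly for $t$ bounded away from $0$. Hence $\max_{\tau\le1}\sigma_k/W_t$ exists, is continuous in $t$, and tends to $0$ as $t\to\infty$. It tends to $\infty$ as $t\to0$, because $\sigma_k(\tau)>0$ for some $\tau<0$. So there are $t_k>0$ and $\tau_k\le1$ with
$$\sigma_k\le W_{t_k}\ \text{ on }(-\infty,1],\qquad\sigma_k(\tau_k)=W_{t_k}(\tau_k)>0 .$$
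On $[0,1]$ we have $W_t(\tau)\ge4\tau^2$, while $\sigma_k\to0$ uniformly by (4.1) and (2.1). Therefore $\limsup\tau_k\le0$.

Define
$$y_k=r_ke^{\tau_k},\qquad R_k=\sqrt{\tau_k^2+t_k},\qquad d_k=\tfrac15\min\{1,R_k\},$$
and let $u_k$ be given by (4.2). For $|y|\le5$ put $\lambda(y)=\log(1+y/L)$, so that $|y|/(2L)\le|\lambda(y)|\le|y|/10$. By (4.3), for large $k$,
$$s_k(y)\le\frac{LA(r_k)}{A(y_k)}\,W_{t_k}\big(\tau_k+\lambda(y)\big)\quad(|y|\le5),\qquad\text{with equality at }y=0. \tag{4.4}$$
In particular $s_k(0)>0$.

**Step 3: contradiction.** We check the three conditions of Proposition 3.4. If $|\tau-\tau_k|\le d_k/2$, then $R_k/2\le\sqrt{\tau^2+t_k}\le2R_k$. For such $\tau$,
$$\frac\alpha{5d_k}\le(\log W_{t_k})'(\tau)=\alpha+\frac2{\sqrt{\tau^2+t_k}}\le\frac1{d_k}.$$
With (4.4), this gives condition 2 for any $\Lambda\ge e^{1/2}$, and condition 3 with $\vartheta=e^{-\alpha/(10L)}$.

For condition 1, pass to a subsequence along which $R_k$ is bounded below or tends to $0$. In the first case, condition 1 holds because $\max s_k\to0$. In the second case $\tau_k\to0$, so $y_k/r_k\to1$, and (4.1) implies $A(y_k)/A(r_k)\to1$. Then (4.4) gives
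$$s_k(y)\le C\big((\tau_k+\lambda(y))^2+t_k\big)\le C(d_k^2+y^2).$$
So all three conditions hold, contradicting Proposition 3.4. ∎

## 5. The remaining cases

To finish the proof of Theorem 2, we show that case (b) is impossible and that case (a) gives a Stokes corner. The exclusion of (b) is known [M, DPY, DYZ]. Here it is a by-product of a lemma that we need in case (a).

**Lemma 5.1.** *In cases (a) and (b), let $u_0$ be the limit of $u_r$.*

1. *If $Y\subset\{y>0\}\setminus\operatorname{supp}u_0$ is compact, then $u_r=0$ on $Y$ for all small $r$.*
2. *Near $0$, $u$ vanishes on $\{y\le|x|/2\}$.*

*Consequently case (b) does not occur.*

*Proof.* (1) Let $B_{3\rho}(z)\Subset\{y>0\}\setminus\operatorname{supp}u_0$. On this disc $u_r\to0$ and $\chi_r\to0$ in $L^1$. By Lemma 2.2, $|D\chi_r|(B_{2\rho}(z))\to0$.

Suppose $u_r\not\equiv0$ in $B_\rho(z)$. By the maximum principle, each circle $\partial B_t(z)$ with $\rho<t<2\rho$ contains an open arc on which $\chi_r=1$. For small $r$, the radii $t$ for which this circle also meets $\{\chi_r=0\}$ in positive length form a set of measure at least $\rho/2$. Slicing by circles gives $|D\chi_r|(B_{2\rho}(z))\ge\rho$, which is impossible for small $r$.

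(2) By (1), $u=0$ on $\{|x|/4\le y\le|x|/2\}$ near $0$. By symmetry it suffices to consider small $x>0$. Put
$$P(x)=\int_0^{x/2}u(x,y)\,dy,\qquad a(x)=\sup\big(\{0\}\cup\{y<x/2:u(x,y)>0\}\big).$$
Then $P(x)=o(x^{5/2})$, since $u_0=0$ on $\{y\le|x|/2\}$. Also $P\le Ca^{5/2}$, since $u\le C(y^+)^{3/2}$.

For a.e. $x$ with $a(x)>0$, the slice $\chi(x,\cdot)$ is locally of bounded variation in $\{y>0\}$ and jumps at $y=a(x)$. The distribution $P''$ is the projection of $\omega|_{\{y<x/2\}}$ to the $x$-axis. So Lemma 2.2 gives, for some $c>0$,
$$P''\ge\sqrt a\ge cP^{1/5}.$$
Thus $P$ is convex and nonnegative with $P(0+)=0$, hence nondecreasing. Multiplying by $P'$ and integrating gives $(P')^2\ge cP^{6/5}$.

If $P(x)>0$ for all small $x>0$, it follows that $(P^{2/5})'$ is bounded below by a positive constant. This contradicts $P=o(x^{5/2})$. So $P=0$ near $0$, which proves (2).

In case (b), parts (1) and (2) give $u=0$ near $0$, contradicting $0\in\mathcal S$. ∎

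We need two more published results.

**(V3)** [VW, Theorem 3.5(i), Lemmas 4.2 and 4.3, Proposition 4.7(i)]. Let $z\in\partial\{u>0\}$ with $\operatorname{Im}z>0$, and put
$$\Psi_u(z,\rho)=\rho^{-2}\int_{B_\rho(z)}(|\nabla u|^2+y\chi)-\rho^{-3}\int_{\partial B_\rho(z)}u^2 .$$
Then $\Psi_u(z,\rho)+\rho$ is nondecreasing in $\rho$, and $\Psi_u(z,0+)$ equals $\frac\pi2\operatorname{Im}z$ or $\pi\operatorname{Im}z$. In the first case every limit of $u(z+\rho w)/\rho$ as $\rho\to0$ has the form $\sqrt{\operatorname{Im}z}\,(w\cdot e)^+$ with $|e|=1$.

**(DS)** [DS, Theorem 1.1]. There is $\bar\varepsilon>0$ with the following property. Let $v$ be a viscosity solution in $B_1$ of $\Delta v=0$ in $\{v>0\}$, $|\nabla v|=Q$ on $\partial\{v>0\}$. Suppose that $0\in\partial\{v>0\}$, $Q(0)=1$, $[Q]_{C^{0,1/2}}\le\bar\varepsilon$, and, for a unit vector $e$,
$$(w\cdot e-\bar\varepsilon)^+\le v(w)\le(w\cdot e+\bar\varepsilon)^+\quad\text{in }B_1.$$
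Then $\partial\{v>0\}$ is a $C^{1,\beta}$ graph in $B_{1/2}$, with a universal $\beta>0$ and universal bounds.

The viscosity condition means the following. If $\phi\in C^2$, and $\phi^+$ touches $v$ from below (above) at a free boundary point where $\nabla\phi\ne0$, then $|\nabla\phi|\le Q$ (respectively $|\nabla\phi|\ge Q$) at that point.

**Proposition 5.2.** *In case (a), the origin is a Stokes corner.*

*Proof.* Let $r_kz_k\to0$ be any sequence of free boundary points, with $r_k>0$ and $|z_k|=1$. By Lemma 5.1 and uniform convergence, a subsequence of $z_k$ converges to some $z_*\in\{e^{i\pi/6},e^{5i\pi/6}\}$. By (V1) and (V3), for small $\rho$,
$$\limsup_k\Psi_{u_{r_k}}(z_k,0+)\le\Psi_U(z_*,\rho)+\rho .$$
As $\rho\to0$ the right side tends to $\frac\pi2\operatorname{Im}z_*$. So the first case of (V3) holds at every free boundary point in a punctured neighbourhood of $0$. Blowing up a touching test function at such a point shows that $u$ is a viscosity solution there, with $Q=\sqrt y$.

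Let $e$ be the inner unit normal of $\{U>0\}$ at $z_*$. Fix a small $\rho>0$ and consider
$$w\mapsto\frac{u_{r_k}(z_k+\rho w)}{\rho\sqrt{\operatorname{Im}z_k}}\qquad(w\in B_1).$$
For large $k$ this function is within $\bar\varepsilon/2$ of $(w\cdot e)^+$. By Lemma 5.1(1) it vanishes on $\{w\cdot e\le-\bar\varepsilon/2\}$. Its Bernoulli coefficient equals $1$ at the origin and has Hölder seminorm $O(\rho)$. So (DS) applies.

Hence, in a fixed neighbourhood of $z_*$, the free boundary of $u_{r_k}$ is a single graph with uniform $C^{1,\beta}$ bounds. These graphs converge to the ray through $z_*$ uniformly, and therefore in $C^1$.

Since the sequence was arbitrary, the free boundary is a $C^1$ curve in a punctured neighbourhood of $0$. As $z\to0$ along it, both $z/|z|$ and the tangent line approach those of the corresponding ray.

For small $x\neq0$, the vertical line through $x$ passes from $\{u=0\}$ into $\{u>0\}$, so it meets the free boundary near $0$. It does so only once, since after rescaling two intersection points would lie on the same graph above. This defines a function $\gamma$ with the required properties. ∎

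Theorem 2 follows from (V1), Proposition 4.1, Lemma 5.1 and Proposition 5.2. As explained in Section 1, Theorem 1 follows from Theorem 2. ∎

## Appendix. Variational solutions satisfy (1.2)

This is the qualitative form of [DYZ, Theorem I], which builds on [DHN]. The second part of the proof below follows an idea of Andersson, Lindgren and Shahgholian [ALS].

Let $\phi=f^2\in L^1_{\rm loc}$. Then $\bar\partial\phi=\partial(y\chi)+\frac i2\chi$, and $\phi=0$ a.e. on $\{u=0\}$. The Beurling transform $\partial T$ is an isometry of $L^2$, so $\phi\in L^2_{\rm loc}$.

*Decay at the line $y=0$.* For real $x_0$, let $n(r)$ be the root mean square of $\phi$ on $B_r(x_0)\Subset\Omega$. On this disc, $\phi$ differs from a holomorphic function by a term of root mean square at most $Cr$. Let $p$ be the first-order Taylor polynomial at $x_0$ of this holomorphic function. For $0<\kappa<\frac12$, the root mean square of $\phi-p$ on $B_{\kappa r}(x_0)$ is at most $C\kappa^2n(r)+Cr/\kappa$.

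Since $\phi=0$ on the lower half-disc, the same bound holds for $p$ there. By equivalence of norms on affine functions, it holds for $p$ on the whole disc. Hence
$$n(\kappa r)\le C\kappa^2n(r)+Cr/\kappa .$$
Fix $\kappa$ with $C\kappa\le\frac12$ and iterate. This gives $n(r)\le Cr$, locally uniformly in $x_0$.

*Pointwise bound.* Let $u(z_0)>0$. Rescale on $B_{(\operatorname{Im}z_0)/2}(z_0)$ if $\operatorname{Im}z_0$ is small, and on a disc of fixed radius otherwise. It then suffices to bound $|\phi(0)|$ when (2.4) holds in $B_1$, $u(0)>0$, and $q$, $|b|$ and $\|\phi\|_{L^2(B_1)}$ are bounded by a given constant.

Let $D_j=B_{2^{-j}}$ and $\lambda_j=|D_j\cap\{u=0\}|/|D_j|$. Let $\Phi_j$ be the holomorphic function in (2.5) for $B=D_j$; that formula uses only (2.4). Then
$$\int_{D_j}|\phi-\Phi_j|^2\le C\lambda_j|D_j| .$$
The difference $\Phi_{j+1}-\Phi_j$ is the integral in (2.6) taken over $D_j\setminus D_{j+1}$. On $D_{j+2}$ it is therefore $O(\lambda_j)$, and its derivative is $O(2^j)$. Summing these derivative bounds shows that the oscillation of $\Phi_j$ on $D_{j+1}$ is bounded independently of $j$.

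Choose a large constant $C_1>|\Phi_0(0)|$. If $|\Phi_j(0)|\ge C_1$, then $|\phi-\Phi_j|\ge C_1/2$ a.e. on $D_{j+1}\cap\{u=0\}$, and so $\lambda_{j+1}\le\lambda_j/2$. Along any run of consecutive indices with $|\Phi_j(0)|\ge C_1$, the increments $|\Phi_{j+1}(0)-\Phi_j(0)|\le C\lambda_j$ therefore have sum at most $2C$. Thus $|\Phi_j(0)|\le C_1+3C$ for all $j$. Since $u(0)>0$, we have $\Phi_j(0)=\phi(0)$ for large $j$. ∎
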